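\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{{\mathbf Z}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\lk}{{\rm Lk}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\tX}{\widetilde X}

\begin{document}

\title{Rigidity of fundamental groups of random clique complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G_\Gamma$ be the fundamental group of the clique complex of an Erd\H{o}s--R\'enyi graph $\Gamma\in G(n,p)$, where $p=n^\alpha$. This group is free for $\alpha<-1/2$ and trivial for $\alpha>-1/3$. We prove that in the whole range
$$-1/2<\alpha<-1/3,$$
where it is hyperbolic, it is a.a.s.\ superrigid for measure equivalence: every countable group measure equivalent to $G_\Gamma$ is virtually isomorphic to $G_\Gamma$. The groups of two independent graphs are not measure equivalent. Every endomorphism of $G_\Gamma$ is inner or has finite image. Every free ergodic probability measure preserving action of $G_\Gamma$ is virtually determined by its orbits, and also by its von Neumann algebra. These results follow from a classification of measurable cocycles which needs no integrability assumption.
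\end{abstract}

\section{Introduction}

Every graph $\Gamma$ spans a simplicial complex $X_\Gamma$, its {\it clique complex}, whose simplexes are the complete subgraphs of $\Gamma$. We draw $\Gamma$ from the Erd\H{o}s--R\'enyi space $G(n,p)$: the vertex set is $[n]=\{1,\dots,n\}$, and each pair is an edge with probability $p=p(n)$, independently of the other pairs. A property holds {\it a.a.s.} if its probability tends to $1$ as $n\to\infty$. Our subject is the group
$$G_\Gamma=\pi_1(X_\Gamma).$$
The following statement collects results of Kahle, of Babson, and of Costa, Farber and Horak.

\vskip 0.3cm\noindent
{\bf Theorem:} [See \cite{Kahle1}, \cite{Kahle2}, \cite{Babson}, \cite{CFH}] {\it Let $p=n^\alpha$ with $\alpha>-1$. Then a.a.s.:
\begin{enumerate}
\item[{\rm (a)}] if $\alpha<-1/2$, the group $G_\Gamma$ is free;
\item[{\rm (b)}] if $-1/2<\alpha<-1/3$, it is a nontrivial hyperbolic group with property (T), which has cohomological dimension two for $\alpha<-11/30$ and has 2-torsion for $\alpha>-11/30$;
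\item[{\rm (c)}] if $\alpha>-1/3$, it is trivial.
\end{enumerate}}

Newman \cite{Newman} has since described part of the transition from (a) to (b).

These results describe what the groups in (b) have in common. They do not say whether different graphs give different groups, or whether $G_\Gamma$ has symmetries or relatives that cannot be seen in the complex. Questions of this kind are among the basic problems on random groups, see \cite{Ollivier}. Kapovich, Schupp and Shpilrain \cite{KSS} proved isomorphism rigidity for generic one-relator groups, and Mackay \cite{Mackay} separated random groups of small density and very different relator lengths by conformal dimension. In the range (b), a general theorem of Paulin \cite{Paulin} shows that ${\rm Out}(G_\Gamma)$ is finite.

We study rigidity for a relation much weaker than isomorphism. Following Gromov, two countable groups are {\it measure equivalent} if they have a {\it coupling}, that is, a standard measure space with commuting measure preserving actions of the two groups, each having a fundamental domain of finite positive measure. Commensurable groups are measure equivalent. So are lattices in one locally compact second countable group, and groups acting properly and cocompactly on one proper metric space.

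Throughout the paper $\epsilon\in(0,1/12)$ is fixed and
\begin{equation}\label{range}
n^{-1/2+\epsilon}\le p\le n^{-1/3-\epsilon}.
\end{equation}
Our main result is the following.

\vskip 0.3cm\noindent
{\bf Theorem A:} [See Theorem \ref{ME}] {\it The group $G_\Gamma$ a.a.s.\ has the following property. A countable group $H$ is measure equivalent to $G_\Gamma$ if and only if there is a homomorphism $H\to G_\Gamma$ with finite kernel and with image of finite index.}
\vskip 0.3cm

This property is called {\it measure equivalence superrigidity}. The subject began with Furman's theorem on higher rank lattices \cite{Furman}. Superrigidity is known for mapping class groups \cite{Kida}, for ${\rm Out}(F_N)$ with $N\ge3$ \cite{GH}, and for many Higman groups \cite{HH}. None of these groups is hyperbolic. For lattices in real hyperbolic spaces, rigidity was proved in \cite{BFS} for couplings that satisfy an integrability condition. To our knowledge, no infinite hyperbolic group was previously known to be superrigid. For recent work on measure equivalence invariants of random groups in another model, see \cite{DS}.

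Different graphs give different groups, in the same strong sense.

\vskip 0.3cm\noindent
{\bf Theorem B:} [See Theorem \ref{distinct}] {\it Let $\Gamma\in G(n,p)$ and $\Gamma'\in G(n',p')$ be independent, where both pairs of parameters satisfy (\ref{range}). The probability that $G_\Gamma$ and $G_{\Gamma'}$ are measure equivalent tends to $0$ as $\min(n,n')\to\infty$. Moreover, after a set of graphs of probability $o(1)$ is discarded from $G(n,p)$, every measure equivalence class has probability at most $e^{-\sqrt n}$.}
\vskip 0.3cm

The next statement is an analogue of Mostow rigidity.

\vskip 0.3cm\noindent
{\bf Theorem C:} [See Corollary \ref{homs}] {\it A.a.s., every homomorphism from a finite index subgroup of $G_\Gamma$ to $G_\Gamma$ either has finite image or is the restriction of an inner automorphism. In particular ${\rm Out}(G_\Gamma)=1$.}
\vskip 0.3cm

Below, ``p.m.p.'' stands for ``probability measure preserving''.

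\vskip 0.3cm\noindent
{\bf Theorem D:} [See Corollary \ref{OE}] {\it The group $G_\Gamma$ a.a.s.\ has the following property. Let $G_\Gamma\curvearrowright\Omega$ and $H\curvearrowright\Omega'$ be any free ergodic p.m.p.\ actions, where $H$ is countable. Suppose that they are orbit equivalent, or that the von Neumann algebras $L^\infty(\Omega)\rtimes G_\Gamma$ and $L^\infty(\Omega')\rtimes H$ are isomorphic. Then $H$ has a finite normal subgroup $F$ such that $H/F$ embeds in $G_\Gamma$ with finite index, and the action on $\Omega$ is induced from the action of $H/F$ on $\Omega'/F$.}
\vskip 0.3cm

The exponents in (\ref{range}) are best possible, since by (a) and (c) the group is free on one side of the range and trivial on the other. Theorems A, C and D are consequences of one result about cocycles. The definitions are recalled in \S\ref{seccocycles}.

\vskip 0.3cm\noindent
{\bf Theorem E:} [See Theorem \ref{self}] {\it A.a.s., every measurable cocycle $G_\Gamma\times\Omega\to G_\Gamma$ over an ergodic p.m.p.\ action is cohomologous either to the identity homomorphism or to a cocycle with values in a finite subgroup.}
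\vskip 0.3cm

We outline the proof. A cocycle gives an equivariant map $f$ from the universal cover of $X_\Gamma$ to a hyperbolic graph. We first modify $f$ so that almost all edges have images of bounded length. On a link with $N$ vertices, $f$ is then described by $O(N\log n)$ bits, which is much less than the number of edges in the link. If the target is independent of $\Gamma$, it follows that $f$ cannot tell adjacent pairs of the link from independent pairs. The images of random walks then do not escape, and the cocycle takes values in a finite group, up to cohomology.

If the target is the universal cover itself, $f$ may recognise an edge $yz$ of the link. The central step, Proposition \ref{local}, shows that it can do so in only one way: a certain geodesic must run through a lift of the edge $yz$, chosen from a list of bounded size. This gives a small correlation between the cocycle and the identity, which the spectral gap of the links turns into equality.

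Several tools are borrowed. The spectral lemma is Garland's method, in the forms given in \cite{Zuk}, \cite{Oppenheim} and \cite{DD}. The modification of $f$ is modelled on the harmonic maps of \cite{Gromov} and \cite{IN}, and on the local correction of \cite{EK}. Maps from a random graph to an independent target were studied in \cite{MN}, and a counting argument for representations of random groups appears in \cite{KL}. Closed sets of vertices are those of Shelah and Spencer \cite{SS}. Lemma \ref{pin} is a version of the conditioning argument of \cite{RT}. From \cite{CFH} we use the uniform isoperimetric inequality and the description of the fundamental groups of sparse 2-complexes.

Our results have limits. We do not prove quasi-isometric rigidity, because our averaging needs an invariant measure. Theorem B compares independent graphs, and does not assert that $G_\Gamma$ determines $\Gamma$. We say nothing about $p=n^{-1/2+o(1)}$ or $p=n^{-1/3-o(1)}$. Finally, we do not know whether $G_\Gamma$ has any proper subgroup of finite index; hyperbolic groups need not be residually finite \cite{OpenAI}.

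We end with notation. We write $G=G_\Gamma$, and $X$ for the 2-skeleton of $X_\Gamma$. The universal cover of $X$ is $\tX$, and its vertex set is $V$. The group $G$ acts freely on $V$, and $\bar x\in[n]$ is the image of $x\in V$. The link $\lk(x)$ is identified with the graph induced by $\Gamma$ on the neighbours of $\bar x$. For $U\subset[n]$, the induced subgraph and subcomplex are $\Gamma[U]$ and $X[U]$, and $e(U)$ is the number of edges of $\Gamma[U]$.

Graphs carry the path metric $d$, with balls $B(o,R)$. A graph is {\it $\delta$-hyperbolic} if the Gromov products of its vertices satisfy $(a|c)_o\ge\min\{(a|b)_o,(b|c)_o\}-\delta$. A quantity is {\it bounded} if it is at most a constant independent of $n$. We always assume that $n$ is large in terms of $\epsilon$ and of such constants. The terms $o(1)$ depend on nothing else.

\section{Typical graphs}

Put
$$N=np,\qquad D=np^2,\qquad \lambda=n^{-\epsilon/2}.$$
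Then $n^{1/2}\le N\le n^{2/3}$ and $D\ge n^{2\epsilon}$. Fix $\kappa_0$ and a rational number $\kappa$ with
$$(1/3+\epsilon)^{-1}<\kappa_0<\kappa<3,$$
and put $C_0=\kappa/(\kappa-\kappa_0)$. A set of at most $\log n$ vertices will be called {\it small}.

\begin{definition}
The graph $\Gamma$ is typical if it has the following properties.
\begin{enumerate}
\item[{\rm (T1)}] Every vertex has $(1\pm\lambda)N$ neighbours, and every two vertices have $(1\pm\lambda)D$ common neighbours.
\item[{\rm (T2)}] For the simple random walk on any link, all eigenvalues except the top one lie in $[-\lambda,\lambda]$.
\item[{\rm (T3)}] Every small set $U$ satisfies $e(U)\le\kappa_0|U|$.
\item[{\rm (T4)}] Every null-homotopic edge loop of length $l$ in $X$ has a simplicial filling with at most $l/c_\epsilon$ triangles.
\item[{\rm (T5)}] There is an induced 4-cycle, with vertex set $U$, such that $e(U\cup S)-e(U)\le\kappa|S|$ for every set $S$ of at most $4C_0$ other vertices.
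\end{enumerate}
\end{definition}

\begin{lemma}
There is $c_\epsilon>0$ such that $\Gamma$ is a.a.s.\ typical.
\end{lemma}

\begin{proof}
Property (T1) follows from the Chernoff bound. Given its vertex set, a link is an Erd\H{o}s--R\'enyi graph of expected degree $(1+o(1))D$. By \cite{CR}, its nontrivial eigenvalues are $O(\sqrt{\log n/D})$ with probability at least $1-n^{-2}$. This gives (T2). Property (T3) fails with probability at most $\sum_{1\le v\le\log n}n^v(v^2p)^{\kappa_0v}=o(1)$. Property (T4) is Theorem 4.2 of \cite{CFH}, applied with $\epsilon/2$.

By (T1) there are $(1+o(1))N^4$ labelled 4-cycles. The expected number of those that have a chord, or a set $S$ violating (T5), is $O(N^4(p+np^\kappa))=o(N^4)$. Now (T5) follows from Markov's inequality.
\end{proof}

From now on $\Gamma$ is typical. By (T4), the 1-skeleton of $\tX$ is $\delta$-hyperbolic with $\delta$ depending only on $\epsilon$, see \cite[III.H.2.9]{BH}.

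A {\it random triangle} $(x,y,z)$ is a lift to $\tX$ of a uniformly random ordered triangle of $X$. We shall average only $G$-invariant quantities, so the choice of the lift does not matter. Given $x$, the pair $(y,z)$ is a uniformly random oriented edge of $\lk(x)$. We write $\PP_x$ and $\E_x$ for this conditional law, and $\mu_x$ for the law of $y$. We write $\PP_x^*$ and $\E_x^*$ for the law under which $y$ and $z$ are {\it independent}, each with distribution $\mu_x$. By (T1), $\mu_x$ is uniform up to a factor $1+o(1)$.

Property (T2) says that any maps $u,v$ from $\lk(x)$ to a real Hilbert space satisfy
\begin{equation}\label{mixing}
\left|\E_x\langle u(y),v(z)\rangle-\E^*_x\langle u(y),v(z)\rangle\right|\le\lambda\,\sigma(u)\sigma(v),
\end{equation}
where $\sigma(u)^2=\int\|u\|^2d\mu_x-\|\int u\,d\mu_x\|^2$.

The {\it random walk} on $V$ moves from $x$ to $y$ with probability $\mu_x(y)$. Its projection to $\Gamma$ is reversible, and the first vertex of a random triangle has the stationary law.

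Let $\HH$ be an orthogonal representation of $G$. Equivariant maps $u:V\to\HH$ form a Hilbert space with $\|u\|^2=\E\|u(x)\|^2$. The operator
$$Tu(x)=\int u\,d\mu_x$$
on this space is self-adjoint. For an equivariant map $v$ on oriented edges we put $\|v\|^2=\E\|v(y,z)\|^2$. The constant equivariant maps are given by the invariant vectors of $\HH$.

\begin{lemma}\label{garland}
If $u$ is orthogonal to all constant equivariant maps, then
$$\|Tu\|\le2\lambda\|u\|\qquad\mbox{and}\qquad|\E\langle u(x),v(y,z)\rangle|\le3\lambda\|u\|\,\|v\|$$
for every equivariant map $v$ on oriented edges.
\end{lemma}

\begin{proof}
Averaging (\ref{mixing}) over $x$, we obtain for every equivariant $w$
$$\left|\langle w,Tw\rangle-\|Tw\|^2\right|\le\lambda\left(\|w\|^2-\|Tw\|^2\right).$$
So every $t$ in the spectrum of $T$ satisfies $|t-t^2|\le\lambda(1-t^2)$, whence $t=1$ or $|t|\le2\lambda$. A map with $Tw=w$ is constant, since $\E\|w(x)-w(y)\|^2=2\langle w,w-Tw\rangle$. This proves the first inequality.

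For the second, apply (\ref{mixing}) in the link of $y$ to $u$ and $v(y,\cdot)$, and average over $y$. This gives the bound $\|Tu\|\|v\|+\lambda\|u\|\|v\|$.
\end{proof}

Property (T2) also implies that $G$ has property (T), see \cite{Zuk}.

\section{Sampling in a link}

The result of this section says that a labelling of a link cannot recognise an edge without using that edge.

\begin{definition}
Fix an integer $m$. A test consists of a set $\mathcal L$ of at most $n^m$ labels and a rule, both independent of $\Gamma$. To each quadruple $(y,z,a,b)$, where $y\ne z$ lie in $[n]$ and $a,b\in\mathcal L$, the rule assigns a family of graphs on $[n]$, called witnesses. A witness has at most $m$ edges, possibly none, and does not contain the edge $yz$. The quadruple passes the test if $\Gamma$ contains one of its witnesses.
\end{definition}

\begin{lemma}\label{sampling}
For every test there is an event of probability at most $e^{-\sqrt n}$ outside which every typical $\Gamma$ has the following property. For each vertex $x$ and all labellings $y\mapsto a_y$, $z\mapsto b_z$ of $\lk(x)$,
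$$\PP_x\big((y,z,a_y,b_z)\mbox{ passes}\big)\le\PP^*_x\big((y,z,a_y,b_z)\mbox{ passes}\big)+o(1).$$
\end{lemma}

\begin{proof}
Condition on the set of neighbours of $x$ in $\Gamma$, which we may assume has at most $2N$ elements. Fix the two labellings and a set $S$ of neighbours. Let $Q_S$ be the set of ordered pairs of vertices of $S$ that have a witness in $\Gamma$ with no edge inside $S$. Let $q_S$ be the number of pairs in $Q_S$ that are edges of $\Gamma$.

The set $Q_S$ is determined by the part of $\Gamma$ not inside $S$. Given this part, $q_S$ is a sum of independent variables with values in $[0,2]$. It has mean $p|Q_S|$ and variance at most $8pN^2$. By Bernstein's inequality,
\begin{equation}\label{bern}
q_S\le p|Q_S|+\lambda pN^2
\end{equation}
except with probability $\exp(-\lambda^2ND/20)$. There are at most $n\,2^{2N}n^{4mN}$ choices of $x$, $S$ and the labellings, and $\lambda^2D\ge n^\epsilon$. So (\ref{bern}) holds for all choices, outside an event of probability $e^{-\sqrt n}$.

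Now fix $\Gamma$, $x$ and the labellings. Let $Q$ be the set of ordered pairs that pass, and let $q$ be the number of these that are edges. Choose $S$ by keeping each neighbour with probability $\theta=\lambda^{1/3}$. Every edge of a witness for $(y,z)$ has an endpoint outside $\{y,z\}$. Hence a pair in $Q$ lies in $Q_S$ with probability between $\theta^2(1-m\theta)$ and $\theta^2$. Averaging (\ref{bern}) gives
$$(1-m\theta)q\le p|Q|+\theta pN^2.$$
By (T1), the link has $(1+o(1))pN^2$ oriented edges and $\mu_x$ is nearly uniform. The lemma follows.
\end{proof}

\section{Closed sets of vertices}

For $U\subset[n]$ put $\rho(U)=\kappa|U|-e(U)$. Then
\begin{equation}\label{submod}
\rho(A)+\rho(B)=\rho(A\cup B)+\rho(A\cap B)+e(A\setminus B,B\setminus A),
\end{equation}
where the last term counts the edges between the two sets.

For a bounded set $U$, let $r(U)$ be the minimum of $\rho$ over the small supersets of $U$. By (T3), a minimiser $W$ satisfies $(\kappa-\kappa_0)|W|\le\kappa|U|$, so $|W|\le C_0|U|$. By (\ref{submod}), the union of two minimisers is a minimiser. We denote the largest minimiser by $\cl(U)$, and call $U$ {\it closed} if $\rho(U)=r(U)$.

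The set $\cl(U)$ is closed. A set $U$ fails to be closed exactly when some set $S$ of at most $C_0|U|$ other vertices satisfies $e(U\cup S)-e(U)>\kappa|S|$. In particular, the 4-cycle in (T5) is closed.

We use the following result, see \cite[Corollary 5.9]{CFH} and \cite{Babson}. {\it If every nonempty subgraph of a connected finite 2-complex has fewer than three times as many edges as vertices, then the fundamental group of the complex is a free product of copies of $\Z$ and $\Z_2$.} By (T3) it applies to the components of $X[U]$ for every small $U$.

\begin{lemma}\label{convex}
Let $U\subset U'$ be bounded sets, with $U$ closed. Let $W$ be the universal cover of a component of $X[U']$, and let $\widehat U\subset W$ be the preimage of $X[U]$. Then every component of $\widehat U$ is simply connected. It is also convex: it contains every geodesic of $W$ joining two of its vertices.
\end{lemma}

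\begin{proof}
Call a simplex of $W$ {\it new} if it is not in $\widehat U$. Every new simplex has a new vertex.

Since $U$ is closed, each $S\subset U'\setminus U$ meets at most $\kappa|S|$ edges of $\Gamma[U\cup S]$. By the fractional form of Hall's theorem, each edge of $\Gamma[U']$ not inside $U$ can divide a unit charge among its endpoints outside $U$, so that no vertex receives more than $\kappa$. These charges lift to $W$.

Let $\zeta$ be a nonempty finite set of new triangles, regarded as a chain modulo $2$. Let $\Sigma$ be the subcomplex it spans, with $v$ new vertices, $e$ new edges and $t$ triangles. Then $v\ge1$, and the charges give
\begin{equation}\label{sparse}
e\le\kappa v<3v.
\end{equation}
We also have $v-e+t\le b_0+b_2$, where the $b_i$ are the Betti numbers modulo $2$ of the pair $(\Sigma,\Sigma\cap\widehat U)$.

Suppose first that $\partial\zeta$ is nonzero and lies in $\widehat U$. Splitting $\zeta$ into minimal relative cycles, we may assume that it is one of them. Then $b_2=1$. Also $b_0=0$, because $\Sigma$ is connected and meets $\widehat U$. Every new edge of $\Sigma$ lies in at least two triangles, and $\partial\zeta$ has at least three edges. So $3t\ge2e+3$ and $3v\le3+3e-3t\le e$, contrary to (\ref{sparse}).

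Every 1-cycle of $\widehat U$ bounds in $W$, so it follows that $H_1(\widehat U;\Z_2)=0$. By Kurosh's theorem, the fundamental group of a component of $\widehat U$ is a free product of copies of $\Z$ and $\Z_2$. It is therefore trivial.

Now let $\gamma$ be a geodesic with both ends in one component of $\widehat U$. Suppose that its set $\gamma'$ of new edges is nonempty. Close up $\gamma$ by a path in $\widehat U$, fill the loop, and discard the triangles of $\widehat U$. This gives a set $\zeta$ of new triangles with $\partial\zeta=\gamma'+\beta$, where $\beta$ lies in $\widehat U$. Take such a $\zeta$ of minimal size.

Then $\zeta$ contains no nonzero relative cycle, so $b_2=0$. Also $b_0=0$: the triangles of a component of $\Sigma$ missing $\widehat U$ would have their boundary inside the path $\gamma$, and so would form a cycle. The chain $\beta+(\gamma-\gamma')$ has the same boundary as $\gamma$, so it contains a path between the ends of $\gamma$. Since $\gamma$ is a geodesic, $|\beta|\ge|\gamma'|$. Hence
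$$3t\ge2e-|\gamma'|+|\beta|\ge2e,$$
and $3v\le3e-3t\le e$. This again contradicts (\ref{sparse}).
\end{proof}

\begin{corollary}\label{geod}
Let $U$ be a bounded closed set and let $\gamma_0$ be a path of bounded length in $\Gamma[U]$. Let $\gamma$ be the projection of any geodesic of $\tX$ joining the ends of a lift of $\gamma_0$. Then $\gamma$ lies in $\Gamma[U]$ and is homotopic to $\gamma_0$ in $X[U]$.
\end{corollary}

Homotopies of paths always fix the endpoints.

\begin{proof}
By (T4), the two paths are homotopic in $X[U']$ for a bounded set $U'\supset U$. The path $\gamma$ lifts to a geodesic in the universal cover of its component of $X[U']$, because a shorter path there would give a shorter path in $\tX$. Apply Lemma \ref{convex}.
\end{proof}

\begin{theorem}\label{icc}
The group $G$ is a non-elementary hyperbolic group, and all its nontrivial conjugacy classes are infinite.
\end{theorem}

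\begin{proof}
Consider the 4-cycle in (T5). By Corollary \ref{geod}, every subpath of bounded length in the lift of its iterates is a geodesic. Local geodesics in a hyperbolic space are quasi-geodesics \cite[III.H.1.13]{BH}, so the cycle represents an element of infinite order. An infinite hyperbolic group with property (T) is non-elementary. In such a group, the elements with finite conjugacy class form a finite normal subgroup $F$. We show that $F=1$.

There are a vertex $o\in V$ and a number $C$, depending only on $\delta$, with $d(o,go)\le C$ for all $g\in F$; see \cite[III.$\Gamma$.3]{BH}. By (T1), there is a loop $h$ at $\bar o$ of length at most $8$ which has infinite order in $G$. Suppose that $1\ne g\in F$. Let $U$ be a bounded closed set containing $h$ and the projection of a geodesic from $o$ to $go$.

Let $F_U\subset\pi_1(X[U],\bar o)$ consist of the classes of those loops in $\Gamma[U]$ that are projections of geodesics from $o$ to points of $Fo$. This set is finite and contains a nontrivial element. By Corollary \ref{geod}, it is closed under products and under conjugation by $h^{\pm1}$. So a nontrivial finite subgroup of $\pi_1(X[U],\bar o)$ has infinite normaliser. This is impossible in a free product of copies of $\Z$ and $\Z_2$.
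\end{proof}

The last lemma of this section puts two independent random sets in general position over a bounded set.

\begin{lemma}\label{pin}
For every $l$ and $\eta>0$ there is $M_0$ with the following property. Let $\mathbf A,\mathbf B$ be independent random subsets of $[n]$, and let $U_0$ be a fixed subset, all of size at most $l$. Then there is a fixed set $U_1\supset U_0$ of size at most $M_0$ such that, with probability at least $1-\eta$, the sets
$$Z=\cl(U_1),\qquad A=\cl(U_1\cup\mathbf A),\qquad B=\cl(U_1\cup\mathbf B)$$
satisfy:
\begin{enumerate}
\item[{\rm (i)}] $A\cap B\subset Z$;
\item[{\rm (ii)}] no edge joins $A\setminus B$ to $B\setminus A$;
\item[{\rm (iii)}] $A\cup B$ is closed.
\end{enumerate}
\end{lemma}

\begin{proof}
For a bounded set $U$ put
$$I(U)=r(U\cup\mathbf A)+r(U\cup\mathbf B)-r(U\cup\mathbf A\cup\mathbf B)-r(U).$$
If $A=\cl(U\cup\mathbf A)$ and $B=\cl(U\cup\mathbf B)$, then (\ref{submod}) gives
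$$I(U)=\big[\rho(A\cap B)-r(U)\big]+e(A\setminus B,B\setminus A)+\big[\rho(A\cup B)-r(U\cup\mathbf A\cup\mathbf B)\big].$$
The three terms are nonnegative, and their vanishing implies (i), (ii), (iii) for $U_1=U$.

Let $S_j$ be the union of $U_0$ with $j$ further independent copies of $\mathbf B$, and put $\phi_j=\E[r(S_j\cup\mathbf A)-r(S_j)]$. Then $0\le\phi_j\le\kappa l$ and $\E I(S_j)=\phi_j-\phi_{j+1}$. So for any fixed $J$ there are $j<J$ and a value $U_1$ of $S_j$ with $\E I(U_1)\le\kappa l/J$. If $q$ is the denominator of $\kappa$, every positive value of $I$ is at least $1/q$. Take $J\ge q\kappa l/\eta$.
\end{proof}

\section{Cocycles and equivariant maps}\label{seccocycles}

Let $G\curvearrowright\Omega$ be a p.m.p.\ action on a standard probability space, and let $H$ be a countable group. A {\it cocycle} is a measurable map $c:G\times\Omega\to H$ with
$$c(g_1g_2,\omega)=c(g_1,g_2\omega)\,c(g_2,\omega).$$
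Null sets are ignored throughout. The cocycles $\varphi(g\omega)c(g,\omega)\varphi(\omega)^{-1}$, where $\varphi:\Omega\to H$ is measurable, are {\it cohomologous} to $c$. We call $c$ {\it degenerate} if it is cohomologous to a cocycle with values in a finite subgroup.

The group $G$ acts on $\Omega\times H$ by $g(\omega,h)=(g\omega,c(g,\omega)h)$. This gives a representation $\HH_c=L^2(\Omega;\ell^2H)$.

\begin{lemma}\label{deg}
A cocycle $c$ over an ergodic action is degenerate if and only if $\HH_c$ has a nonzero invariant vector.
\end{lemma}

\begin{proof}
Let $\xi\ne0$ be invariant. The set $\Phi(\omega)\subset H$ on which $|\xi(\omega)|$ is maximal is finite and nonempty, and $\Phi(g\omega)=c(g,\omega)\Phi(\omega)$. By ergodicity, $\Phi(\omega)=\varphi(\omega)^{-1}\Phi_0$ for a fixed finite set $\Phi_0$ and a measurable $\varphi$. The corresponding cohomologous cocycle takes values in the stabiliser of $\Phi_0$, which is finite. The converse is clear.
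\end{proof}

Let $H$ act on a connected graph $Y$. An {\it equivariant map} is a measurable map $f$ from $\Omega\times V$ to the vertices of $Y$ such that
$$f(g\omega,gx)=c(g,\omega)f(\omega,x).$$
It may be prescribed arbitrarily for $x$ in a set of orbit representatives. We usually omit $\omega$ from the notation, and all averages include an average over $\omega$. Whenever we make a choice depending on $(\omega,x)$, we make it measurably for orbit representatives $x$ and extend it by equivariance.

\begin{theorem}\label{straight}
For every $\delta\ge1$ there is $R=R(\epsilon,\delta)$ with the following property. Let $H$ act on a connected locally finite $\delta$-hyperbolic graph $Y$. Then every cocycle $G\times\Omega\to H$ over an ergodic action has an equivariant map $f$ with
$$\PP\big(d(f(x),f(y))>R\big)=O(\lambda^2),$$
where $(x,y)$ is a side of a random triangle.
\end{theorem}

The proof is in the Appendix. The statement is deterministic: it holds for every typical $\Gamma$ with $n$ large in terms of $\epsilon$ and $\delta$, and $Y$ may depend on $\Gamma$.

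For the rest of this section, fix $C\ge1$. Assume that $Y$ is $C$-hyperbolic with degrees at most $n^C$, and that $H$ acts freely on its vertices with at most $n^C$ orbits. Let $c$ be a nondegenerate cocycle over an ergodic action, and let $f$ and $R$ be as in Theorem \ref{straight}. For the stationary random walk $x_0,x_1,\dots$ on $V$, put
$$P_k=\PP\big(d(f(x_0),f(x_k))\le R\big).$$

The representation $L^2(\Omega;\ell^2Y)$ is a sum of copies of $\HH_c$, so it has no invariant vectors. Let $u(x)$ and $u'(x)$ be the indicator functions of $\{f(x)\}$ and of $B(f(x),R)$. Lemma \ref{garland} gives
$$P_k=\langle u',T^ku\rangle\le(n^C+1)^{R/2}(2\lambda)^k.$$
So $P_K\le1/4$ for some $K=K(\epsilon,C)$. Since $P_1\ge3/4$, there is $k$ with $1\le k<K$ and
$$P_k-P_{k+1}\ge\frac1{2K}.$$

We express this gap inside a link. Given $(\omega,x)$, put $o=f(x)$ and $L=KR$. From each $z\in\lk(x)$ run an independent random walk of $k-1$ steps, and call its endpoint $z^+$. Put
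\begin{equation}\label{labels}
a_y=f(y),\qquad b_z=f(z^+),
\end{equation}
except that any point outside $B(o,L)$ is replaced by $o$. A random $y$ or $z$ is affected by this replacement with probability $o(1)$.

If $(y,z)$ is a random edge of the link, then $y,z,\dots,z^+$ is a stationary walk of $k$ steps. If $y$ and $z$ are independent, then $y,x,z,\dots,z^+$ is a stationary walk of $k+1$ steps. Therefore
\begin{equation}\label{gap}
\E\Big[\PP_x\big(d(a_y,b_z)\le R\big)-\PP^*_x\big(d(a_y,b_z)\le R\big)\Big]\ge\frac1{2K}-o(1).
\end{equation}

\begin{theorem}\label{indep}
Let $H$ and $Y$ be as above. They may depend on $n$, but not on $\Gamma$. Outside an event of probability at most $e^{-\sqrt n}$, if $\Gamma$ is typical then every cocycle $G_\Gamma\times\Omega\to H$ over an ergodic action is degenerate.
\end{theorem}

\begin{proof}
Take as labels the vertices of $Y$ within distance $L$ of a fixed set of orbit representatives. There are $n^{O(1)}$ of them. Let $(y,z,a,b)$ have the edgeless graph as a witness if $d(a,b)\le R$, and no witness otherwise.

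Given a nondegenerate cocycle, we may translate the points (\ref{labels}) by an element of $H$ so that $o$ is a representative. Lemma \ref{sampling}, applied to each outcome of the walks, shows that the left side of (\ref{gap}) is at most $o(1)$. This is a contradiction.
\end{proof}

\section{Cocycles with values in the fundamental group}

We now take $H=G$, and let $Y$ be the 1-skeleton of $\tX$.

\begin{theorem}\label{self}
A.a.s., every cocycle $c:G\times\Omega\to G$ over an ergodic action is either degenerate or cohomologous to the identity, that is, to the cocycle $(g,\omega)\mapsto g$.
\end{theorem}

The metric of the target now depends on $\Gamma$, and the proof of Theorem \ref{indep} fails. The next proposition isolates the reason. For each ordered pair $a,b\in V$ we fix a geodesic $[a,b]$. As $G$ acts freely on $V$, we may do so equivariantly.

\begin{proposition}\label{local}
For every $L$, $R$ and $\eta>0$ there is $M$ such that the following holds a.a.s. Let $x,o\in V$. Give each $y\in\lk(x)$ a point $a_y\in B(o,L)$, and give each $z\in\lk(x)$ a random point $b_z\in B(o,L)$. Then there is a non-random set $\Lambda\subset G$ with $|\Lambda|\le M$ such that
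$$\PP_x\big(d(a_y,b_z)\le R\big)\le\PP^*_x\big(d(a_y,b_z)\le R\big)+\PP_x(\mathcal E)+\eta.$$
Here $\mathcal E$ is the event that $d(a_y,b_z)\le R$ and that $[a_y,b_z]$ contains the edge $h(yz)$ for some $h\in\Lambda$. The probabilities include the randomness of the $b_z$.
\end{proposition}

\begin{proof}
{\it Step 1: the list.} Let $\alpha_y$ and $\beta_z$ be the projections to $\Gamma$ of $[o,a_y]$ and $[o,b_z]$. Under $\PP_x^*$, let $\mathbf A$ consist of $\bar y$ and the vertices of $\alpha_y$, and let $\mathbf B$ consist of $\bar z$ and the vertices of $\beta_z$. Apply Lemma \ref{pin} with $U_0=\{\bar x,\bar o\}$ and with $\eta/2$. We obtain a fixed set $Z$, closed sets $A_y$ depending on $y$, and closed sets $B_z$ depending on $z$ and $b_z$. All of them are bounded and contain $\bar x$ and $\bar o$.

Let $\Lambda$ be the set of all $h\in G$ such that $hx$ is the end of the lift at $o$ of a path in $\Gamma[Z]$ of length at most $L+R+1$. Its size is bounded in terms of $L$, $R$, $\eta$ and $\epsilon$.

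\smallskip
{\it Step 2: general position for edges.} Give $y$ the label $(Z,A_y,\alpha_y)$ and give $z$ the label $(B_z,\beta_z)$. There are $n^{O(1)}$ possible labels. We use Lemma \ref{sampling} for each outcome of the $b_z$ and then average. The first test has the following witnesses, where $U=A_y\cup B_z$:
\begin{itemize}
\item the edgeless graph, if $A_y\cap B_z\not\subset Z$;
\item any single edge other than $\bar y\bar z$ between $A_y\setminus B_z$ and $B_z\setminus A_y$;
\item any set of more than $\kappa|S|$ edges that lie inside $U\cup S$ and meet $S$, where $S$ is a set of at most $C_0|U|$ vertices outside $U$.
\end{itemize}
None of these contains $\bar y\bar z$, since $\bar y,\bar z\in U$. By Lemma \ref{pin}, an independent pair passes with probability at most $\eta/2$. So a random edge of the link passes with probability at most $\eta/2+o(1)$.

Call an edge $(y,z)$ of the link {\it good} if it does not pass this test, if $\bar y,\bar z\notin Z$, and if $\bar y$ has no neighbour in $Z\setminus\{\bar x\}$. By (T1), each vertex other than $\bar x$ has only $o(N)$ neighbours in the link. So a random edge is good with probability at least $1-\eta/2-o(1)$.

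Fix a good edge and write $A=A_y$, $B=B_z$. The set $U=A\cup B$ is closed, and $A\cap B\subset Z$. The only edge between $A\setminus B$ and $B\setminus A$ is $e=\bar y\bar z$. The only triangle of $X[U]$ on $e$ is $\tau=\bar x\bar y\bar z$. Hence
\begin{equation}\label{amalgam}
X[U]=X[A]\cup X[B]\cup\tau\quad\mbox{collapses to}\quad X[A]\cup X[B].
\end{equation}
Suppose that $d(a_y,b_z)\le R$, and let $\gamma$ be the projection of $[a_y,b_z]$. By Corollary \ref{geod}, $\gamma$ lies in $\Gamma[U]$ and is homotopic to $\alpha_y^{-1}\beta_z$ in $X[U]$.

\smallskip
{\it Step 3: the path $\gamma$ avoids $e$.} We use a second test. Its witnesses are the graphs that have all their edges inside $U$, omit $e$, and contain $\alpha_y$, $\beta_z$ and a path of length at most $R$ which is homotopic to $\alpha_y^{-1}\beta_z$ in the clique complex of the witness.

Any pair that passes this test has $d(a_y,b_z)\le R$. If $(y,z)$ is good and $\gamma$ avoids $e$, then $\Gamma[U]-e$ is a witness, by (\ref{amalgam}). By Lemma \ref{sampling}, the $\PP_x$-probability of this case is at most $\PP_x^*(d(a_y,b_z)\le R)+o(1)$.

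\smallskip
{\it Step 4: the path $\gamma$ uses $e$.} We show that $\mathcal E$ occurs, which will finish the proof.

Let $W$ be the universal cover of the component of $X[U]$ containing $\bar o$, with a base point $o'$ over $\bar o$. It maps to $\tX$, sending $o'$ to $o$. Lift $\alpha_y$ and $\beta_z$ to paths from $o'$, and call their ends $a$ and $b$. Then $\gamma$ lifts to a geodesic $\gamma'$ of $W$ from $a$ to $b$.

Call the components of the preimages of $X[A]$ and $X[B]$ in $W$ {\it pieces}. They are convex by Lemma \ref{convex}. Form the bipartite graph $\mathcal T$ whose vertices are the pieces, and whose edges are the components of the preimage of $X[A\cap B]$. By (\ref{amalgam}), the union of the pieces is simply connected. So $\mathcal T$ is a tree.

Map each vertex of $W$ to $\mathcal T$ as follows. A vertex over $A\setminus B$ or $B\setminus A$ goes to its piece. A vertex over $A\cap B$ goes to the midpoint of its edge of $\mathcal T$. A lift of $e$ then maps onto a full edge of $\mathcal T$. Every other edge of $W$ maps to a point or to a half-edge.

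Let $\widehat A$ and $\widehat B$ be the two pieces containing $o'$, and let $\widehat Z$ be the edge of $\mathcal T$ containing $o'$. The lifts of $\alpha_y$ and $\beta_z$ lie in $\widehat A$ and $\widehat B$. So the images of $a$ and $b$ lie in the subtree $\mathcal T_0$ formed by the half-edges at $\widehat A$ and $\widehat B$. Every midpoint in $\mathcal T_0$ is a leaf of $\mathcal T_0$, except that of $\widehat Z$.

Let $y_1z_1$ be an edge of $\gamma'$ over $e$, and let $x_1$ be the third vertex of the lift of $\tau$ on it. Let $\widehat A_1\ni y_1$ and $\widehat B_1\ni z_1$ be the corresponding pieces, and let $\widehat Z_1$ be the edge of $\mathcal T$ containing $x_1$. Orient $\gamma'$ so that $y_1$ comes before $z_1$. Since $z_1\notin\widehat A_1$ and $\widehat A_1$ is convex, no vertex after $y_1$ lies in $\widehat A_1$. Likewise no vertex before $z_1$ lies in $\widehat B_1$.

It follows that the image of $\gamma'$ in $\mathcal T$ meets the midpoint of $\widehat Z_1$ exactly once, and crosses it there. So this midpoint separates the images of $a$ and $b$. It is therefore an interior point of $\mathcal T_0$, and $\widehat Z_1=\widehat Z$.

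Thus $x_1$ lies in $\widehat A\cap\widehat B$. By convexity, so does a geodesic from $o'$ to $x_1$. This geodesic has length at most $L+R+1$ and projects into $A\cap B\subset Z$. The triangle $x_1y_1z_1$ maps to $h(xyz)\subset\tX$ for some $h\in G$, and we have shown that $h\in\Lambda$. The edge $h(yz)$ lies on $[a_y,b_z]$, as required.
\end{proof}

For a cocycle $c:G\times\Omega\to G$ there is a second action of $G$ on $\Omega\times G$, namely
$$g(\omega,h)=(g\omega,\,c(g,\omega)hg^{-1}).$$
Let $\HH'_c=L^2(\Omega;\ell^2G)$ be the resulting representation. If $c$ is cohomologous to the identity, then $\HH'_c$ has a nonzero invariant vector. The converse holds in the following form, without ergodicity.

\begin{lemma}\label{untwist}
If $\HH'_c$ has a nonzero invariant vector, then $c$ is cohomologous to the identity on an invariant subset of $\Omega$ of positive measure.
\end{lemma}

\begin{proof}
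Let $\xi$ be such a vector. Where $\xi(\omega)\ne0$, let $\Phi(\omega)\subset G$ be the finite set on which $|\xi(\omega)|$ is maximal. Then
$$\Phi(g\omega)=c(g,\omega)\Phi(\omega)g^{-1}.$$
Restrict to an invariant set of positive measure on which $|\Phi|$ is constant. The sets $\Phi(\omega)^{-1}\Phi(\omega)$ transform by conjugation. So the function $h\mapsto\PP(h\in\Phi(\omega)^{-1}\Phi(\omega))$ is summable and constant on conjugacy classes. By Theorem \ref{icc} it is supported at $1$. Hence $\Phi(\omega)$ is a single element, and $c(g,\omega)=\Phi(g\omega)g\Phi(\omega)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{self}]
The graph $Y$ satisfies the assumptions of \S\ref{seccocycles} with a constant $C$ depending only on $\epsilon$. So $R$, $K$ and $L$ depend only on $\epsilon$. Assume that $\Gamma$ is typical and satisfies Proposition \ref{local} with these $L,R$ and with $\eta=1/(4K)$.

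Let $c$ be nondegenerate, and take $f$ and $k$ as in \S\ref{seccocycles}. Apply the proposition to the points (\ref{labels}). Its data depend on the values of $f$ at finitely many vertices. So we may choose the lists $\Lambda(\omega,x)$ measurably, with
$$\Lambda(g\omega,gx)=c(g,\omega)\Lambda(\omega,x)g^{-1}.$$
Let $u(\omega,x)\in\ell^2G$ be the indicator function of $\Lambda(\omega,x)$.

For an oriented edge $(y,z)$ of $\tX$ and $h\in G$, let $v(\omega,y,z)(h)$ be the probability, over the walk from $z$ to $z^+$, that the geodesic $[f(y),f(z^+)]$ has length at most $R$ and contains the edge $h(yz)$. Note that $v$ does not depend on $x$.

Both $u$ and $v$ are equivariant maps to $\HH'_c$. We have $\|u\|\le\sqrt M$. Each edge of a geodesic equals $h(yz)$ for at most one $h$, so $\|v\|\le R$. Inequality (\ref{gap}) and Proposition \ref{local} give
$$\E\langle u(x),v(y,z)\rangle\ge\frac1{4K}-o(1).$$
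If $\HH'_c$ had no invariant vectors, Lemma \ref{garland} would bound the left side by $3\lambda R\sqrt M=o(1)$. So it has one. By Lemma \ref{untwist} and ergodicity, $c$ is cohomologous to the identity.
\end{proof}

\begin{corollary}\label{homs}
A.a.s., every homomorphism $\phi:G_0\to G$ from a finite index subgroup $G_0\subset G$ has finite image or is the restriction of an inner automorphism.
\end{corollary}

\begin{proof}
Let $\Omega=G/G_0$, with base point $\omega_0=G_0$. Choose a section $s:\Omega\to G$ with $s(\omega_0)=1$, and apply Theorem \ref{self} to the cocycle $c(g,\omega)=\phi(s(g\omega)^{-1}gs(\omega))$. For $g\in G_0$ we have $g\omega_0=\omega_0$ and $c(g,\omega_0)=\phi(g)$. So $\phi$ is conjugate either to a homomorphism into a finite subgroup or to the inclusion.
\end{proof}

\section{Measure equivalence}

Let $\Sigma$ be a coupling of $G$ and $H$. Let $\Omega\subset\Sigma$ be a fundamental domain for $H$, with normalised measure. For $g\in G$ and $\omega\in\Omega$ there is a unique $c(g,\omega)\in H$ such that the point $g\cdot\omega=(g,c(g,\omega))\omega$ lies in $\Omega$. This defines a p.m.p.\ action of $G$ on $\Omega$, not necessarily ergodic, and a cocycle $c$ over it.

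The representation $\HH_c$ is isomorphic to $L^2(\Sigma)$. It has no invariant vectors, because $G$ is infinite and has a fundamental domain in $\Sigma$.

We shall use the following remark. {\it If $\HH_c$ or $\HH'_c$ has no invariant vectors, then the same is true over almost every ergodic component of $\Omega$.} Indeed, the operator $T$ is the direct integral of the corresponding operators for the components, and its norm is the essential supremum of their norms. By Lemma \ref{garland}, this norm is at most $2\lambda<1$.

\begin{theorem}\label{distinct}
Let $\Gamma'$ be a fixed typical graph with parameters $(n',p')$ satisfying (\ref{range}), where $n'\le n$. The probability that $\Gamma\in G(n,p)$ is typical and that $G_\Gamma$ is measure equivalent to $G_{\Gamma'}$ is at most $e^{-\sqrt n}$.
\end{theorem}

\begin{proof}
The group $G_{\Gamma'}$ acts freely, with $n'$ orbits, on the vertices of a $\delta$-hyperbolic graph with degrees at most $n$. So Theorem \ref{indep} applies to it. By the remark above and Lemma \ref{deg}, a coupling would give a nondegenerate cocycle over an ergodic action.
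\end{proof}

Theorem B follows, since measure equivalence is symmetric and typical graphs have probability $1-o(1)$.

For Theorem A we need a construction of Furman \cite{Furman}, in the form given in \cite[Theorem 6.1]{Kida}; see also \cite{BFS}.

\begin{theorem}[Furman, Kida]\label{furman}
Let $G$ be a countable group in which all nontrivial conjugacy classes are infinite. Suppose that every coupling of $G$ with itself admits a measurable $(G\times G)$-equivariant map to $G$, where $G\times G$ acts on $G$ by left and right multiplication. Then for every coupling $\Sigma$ of $G$ with a countable group $H$ there are a homomorphism $\psi:H\to G$, with finite kernel and image of finite index, and a measurable map $\Psi:\Sigma\to G$ with
$$\Psi((g,h)s)=g\Psi(s)\psi(h)^{-1}.$$
\end{theorem}

\begin{theorem}\label{ME}
The group $G=G_\Gamma$ a.a.s.\ satisfies the hypotheses of Theorem \ref{furman}. Hence a countable group is measure equivalent to $G$ if and only if it maps to $G$ with finite kernel and with image of finite index.
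\end{theorem}

\begin{proof}
The conjugacy classes are infinite by Theorem \ref{icc}. Let $c$ be the cocycle of a coupling $\Sigma$ of $G$ with itself. Choose an invariant set $\Omega_1\subset\Omega$ of maximal measure on which $c$ is cohomologous to the identity.

Suppose that $\Omega\setminus\Omega_1$ has positive measure. Over this set $\HH_c$ has no invariant vectors. Neither has $\HH'_c$, by Lemma \ref{untwist}. So there is an ergodic component over which neither representation has an invariant vector. This contradicts Theorem \ref{self}.

Hence $c(g,\omega)=\Phi(g\cdot\omega)g\Phi(\omega)^{-1}$ for a measurable $\Phi:\Omega\to G$. Define $\Psi_0:\Sigma\to G$ by $\Psi_0((1,h)\omega)=h\Phi(\omega)$. Since $(g,1)\omega=(1,c(g,\omega)^{-1})(g\cdot\omega)$, we have $\Psi_0((g,1)\omega)=\Phi(\omega)g^{-1}$. So $\Psi_0((g,h)s)=h\Psi_0(s)g^{-1}$, and $s\mapsto\Psi_0(s)^{-1}$ is the required map.

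The ``if'' part of the last assertion holds for all countable groups.
\end{proof}

\begin{corollary}\label{OE}
Theorem D holds.
\end{corollary}

\begin{proof}
Popa and Vaes \cite{PV} proved that, for every free ergodic p.m.p.\ action of a non-elementary hyperbolic group, $L^\infty(\Omega)$ is the only Cartan subalgebra of the crossed product up to unitary conjugacy. So an isomorphism of the crossed products gives an orbit equivalence, and it suffices to treat that case.

The common orbit relation, with its counting measure, is a coupling $\Sigma$ of $G$ and $H$. It satisfies $\Sigma/H\cong\Omega$ as $G$-spaces and $\Sigma/G\cong\Omega'$ as $H$-spaces. Take $\psi$ and $\Psi$ from Theorem \ref{furman}, and put $F=\ker\psi$.

The set $\Sigma_0=\Psi^{-1}(1)$ is a fundamental domain for $G$, and it is preserved by the elements $(\psi(h),h)$. With this action of $H$ it is isomorphic to $\Omega'$. Hence $\Sigma/H\cong G\times_H\Sigma_0$, which is the action of $G$ induced from the action of $\psi(H)\cong H/F$ on $\Omega'/F$.
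\end{proof}

\appendix

\section{Appendix: Proof of Theorem \ref{straight}}

We start with an arbitrary equivariant map and alternate two operations. One makes long edges very rare, at the cost of a bounded factor in length. The other reduces the lengths by any given factor. Both rest on the following property of the links.

We regard a set $E$ of oriented edges of $\lk(x)$ as a bipartite graph between two copies of the vertex set of the link. Each copy carries the measure $\mu_x$.

\begin{lemma}\label{chains}
For every $\eta>0$ there is $s=s(\epsilon,\eta)$ such that, for all $x$ and $E$,
$$\PP_x(E)\le\PP_x^*\big(y\mbox{ and }z\mbox{ are joined in }E\mbox{ by a path of length}\le s\big)+\eta.$$
\end{lemma}

\begin{proof}
We first show that any $E$ with $\PP_x(E)\ge\eta$ has a ball of radius $\lceil2/\epsilon\rceil+1$ and measure at least $\eta/4$. Repeatedly delete a vertex $w$ whose remaining edges have probability less than $\eta\mu_x(w)/2$. The total loss is less than $\eta$, so a nonempty subgraph remains. Let $S$ be a set on one side of this subgraph, and let $S'$ be its neighbourhood. By (\ref{mixing}),
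$$\tfrac12\eta\,\mu_x(S)\le\mu_x(S)\mu_x(S')+\lambda\sqrt{\mu_x(S)\mu_x(S')}.$$
So either $\mu_x(S')\ge\eta/4$, or $\mu_x(S')\ge(\eta/4\lambda)^2\mu_x(S)\ge n^{\epsilon/2}\mu_x(S)$. A single vertex has measure at least $1/n$, and the claim follows.

Now remove clusters of vertices, as long as the edges of $E$ among the remaining vertices have probability at least $\eta$. At each step take a ball as above in the remaining graph. Increase its radius, by at most $\lceil2/\eta^2\rceil$, until the next sphere has measure at most $\eta^2$, and remove this ball.

There are at most $8/\eta$ clusters, and their diameters are bounded in terms of $\epsilon$ and $\eta$. The edges of $E$ that are not inside a cluster have probability at most $9\eta$. Let $Y_i$ and $Z_i$ be the two sides of the $i$-th cluster. By (\ref{mixing}) and the Cauchy--Schwarz inequality, the edges inside clusters have probability at most $\sum_i\mu_x(Y_i)\mu_x(Z_i)+\lambda$. This proves the lemma with $10\eta$ in place of $\eta$.
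\end{proof}

\begin{lemma}\label{squares}
For every $\tau>0$ there is $R_1=R_1(\epsilon,\delta,\tau)$ with the following property. If $R\ge R_1$ and the points $a_y,b_z$, for $y,z\in\lk(x)$, lie in a ball $B(o,R)$ of a $\delta$-hyperbolic graph, then
$$\E_x\,d(a_y,b_z)^2\ge\E^*_x\,d(a_y,b_z)^2-\tau R^2.$$
\end{lemma}

\begin{proof}
Fix an integer $J\ge28/\tau$, and take $s$ from Lemma \ref{chains} with $\eta=J^{-3}$. Let $R\ge2sJ\delta$. Define the {\it level} of a point $a$ to be $\lfloor Jd(o,a)/R\rfloor\in\{0,\dots,J\}$.

Fix $t\ge0$ and two levels $i,j$. Let $E$ consist of the edges $(y,z)$ for which $a_y$ has level $i$, $b_z$ has level $j$, and $d(a_y,b_z)\le t$. Each such edge satisfies $2(a_y|b_z)_o\ge(i+j)R/J-t$. Along a path of length at most $s$ in $E$, hyperbolicity lowers this bound by at most $2s\delta$. So any pair $(y,z)$ joined by such a path has levels $i,j$ and satisfies
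$$d(a_y,b_z)\le t+2R/J+2s\delta\le t+3R/J.$$
Apply Lemma \ref{chains} and sum over the $(J+1)^2$ pairs of levels:
$$\PP_x\big(d(a_y,b_z)\le t\big)\le\PP_x^*\big(d(a_y,b_z)\le t+3R/J\big)+4/J.$$
All the distances are at most $2R$. Integrating against $2t\,dt$ over $[0,2R]$ gives the assertion with error $12R^2/J+16R^2/J\le\tau R^2$.
\end{proof}

Call an equivariant map $f$ {\it $(R,\theta)$-short} if $\PP(d(f(x),f(y))>R)\le\theta$. Given $f$ and $R$, an edge $xy$ of $\tX$ is {\it short} if $d(f(x),f(y))\le R$.

\begin{lemma}\label{tail}
There are $s=s(\epsilon)$ and an absolute constant $C_1$ such that, if an $(R,1/10)$-short map exists, then a $(2sR,C_1\lambda^2)$-short map exists.
\end{lemma}

\begin{proof}
Let $f$ be $(R,1/10)$-short. Let $v(\omega,y,z)$ be the indicator of the event that $yz$ is short, and put
$$u(\omega,x)=\E_x\,v(\omega,y,z)-\E v.$$
These are equivariant maps to $L^2(\Omega)$. By ergodicity, $u$ is orthogonal to the constant equivariant maps. Lemma \ref{garland} gives
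$$\|u\|^2=\E\langle u(x),v(y,z)\rangle\le3\lambda\|u\|.$$
So, outside a set of pairs $(\omega,x)$ of probability $O(\lambda^2)$, a random edge of $\lk(x)$ is short with probability at least $0.85$.

For the remaining pairs $(\omega,x)$, Lemma \ref{chains} with $\eta=0.1$ gives $\PP_x^*(d(f(y),f(z))\le sR)\ge3/4$. Hence we can choose a point $f'(x)$ such that the set
$$S_x=\{z\in\lk(x):d(f'(x),f(z))\le sR\}$$
has $\mu_x(S_x)\ge3/4$. For the exceptional pairs put $f'(x)=f(x)$.

Consider the proportion of the common neighbours of $x$ and $y$ that lie in $S_x$, as a function of $y\sim\mu_x$. It has mean $\mu_x(S_x)$, and by (T2) its variance is at most $\lambda^2$. So it exceeds $1/2$ except with probability $16\lambda^2$. The same holds with $x$ and $y$ exchanged. Thus, except with probability $O(\lambda^2)$, some common neighbour of $x$ and $y$ lies in $S_x\cap S_y$. Then $d(f'(x),f'(y))\le2sR$.
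\end{proof}

\begin{lemma}\label{contract}
For every $\theta>0$ there is $R_0=R_0(\epsilon,\delta,\theta)$ such that, if $R\ge R_0$ and an $(R,C_1\lambda^2)$-short map exists, then a $(\theta R,1/10)$-short map exists.
\end{lemma}

\begin{proof}
Let $f$ be the given map, and assume $R\ge\delta$. For $z\in\lk(x)$, put $f_x(z)=f(z)$ if $xz$ is short, and $f_x(z)=f(x)$ otherwise. Let $b(x)$ be a vertex of $Y$ minimising
$$F_x(w)=\int d(w,f_x(z))^2\,d\mu_x(z).$$
Since $F_x(f(x))\le R^2$, a minimiser exists and lies in $B(f(x),2R)$. We show that the equivariant map $b$ is $(\theta R,1/10)$-short.

Put $l=d(b(x),b(y))$. If $xy$ is short, let $m_x(y)$ be a vertex in the middle of a geodesic from $b(x)$ to $b(y)$. Otherwise put $m_x(y)=f(x)$. In both cases $m_x(y)\in B(f(x),5R)$.

Let $\mathcal G$ be the event that all three sides of the random triangle $(x,y,z)$ are short. It has probability $1-O(\lambda^2)$. On $\mathcal G$, let $d_1$ and $d_2$ be the distances from $f(z)$ to $b(x)$ and $b(y)$, and put $a=\max(d_1,d_2)-l/2$. Then $0\le a\le3R$. By the triangle inequality $\min(d_1,d_2)\ge|a-l/2|$, so
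$$\tfrac12(d_1^2+d_2^2)\ge a^2+l^2/4.$$
The four-point form of hyperbolicity gives $d(m_x(y),f(z))\le a+2\delta+1$. Hence, on $\mathcal G$,
$$l^2/4\le\tfrac12(d_1^2+d_2^2)-d(m_x(y),f_x(z))^2+O(\delta R).$$

We take expectations over $\mathcal G$. By symmetry, $d_1^2$ and $d_2^2$ contribute equally, and each contributes at most $\E F_x(b(x))$. Therefore
$$\tfrac14\E\big[l^2\,1_{\mathcal G}\big]\le\E\Big[F_x(b(x))-\E_x\,d(m_x(y),f_x(z))^2\Big]+O(\delta R+\lambda^2R^2).$$
Apply Lemma \ref{squares} in the ball $B(f(x),5R)$. For large $R$ it gives
$$\E_x\,d(m_x(y),f_x(z))^2\ge\int F_x(m_x(y))\,d\mu_x(y)-25\tau R^2\ge F_x(b(x))-25\tau R^2.$$
Thus
$$\E\big[l^2\,1_{\mathcal G}\big]\le\big(100\tau+O(\delta/R)+O(\lambda^2)\big)R^2.$$
Take $\tau=\theta^2/4000$. If $R$ and $n$ are large, Markov's inequality gives $\PP(l>\theta R)\le1/10$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{straight}]
Take $s$ from Lemma \ref{tail}, and take $R_0$ from Lemma \ref{contract} with $\theta=1/(4s)$. Any equivariant map is $(R,1/10)$-short for some finite $R$, since $Y$ is connected.

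If $R\ge R_0$ and an $(R,1/10)$-short map exists, then Lemma \ref{tail} followed by Lemma \ref{contract} gives an $(R/2,1/10)$-short map. The lower bounds on $n$ in these lemmas do not depend on $R$. After finitely many steps we reach an $(R_0,1/10)$-short map. A last application of Lemma \ref{tail} proves the theorem with $R=2sR_0$.
\end{proof}

\end{document}
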